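\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\epsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\oB}{\mathcal B}
\newcommand{\oE}{\mathcal E}
\newcommand{\oH}{\mathcal H}
\newcommand{\oN}{\mathcal N}
\newcommand{\oQ}{\mathcal Q}
\newcommand{\oT}{\mathcal T}
\newcommand{\oW}{\mathcal W}
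\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}

\title[The maximum of the argument of the zeta function]{The maximum in short intervals and the exponential moments of the argument of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi S(t)=\arg\zeta(\frac12+it)$ and let $\tau$ be uniformly distributed on $[T,2T]$. We prove that the maximum of $\pi S$ on $[\tau,\tau+1]$ equals
$$\log\log T-\tfrac34\log\log\log T$$
up to a tight error, and that the same holds for $-\pi S$. This is the tightness form of the Fyodorov--Hiary--Keating conjecture for the argument of the zeta function. We also show that the mean of $e^{\lambda\pi S(\tau)}$ has order $(\log T)^{\lambda^2/4}$ for $|\lambda|<8/3$. No hypothesis on the zeros is used.
\end{abstract}

\maketitle

\section{Introduction}

Let $N(t)$ be the number of zeros $\rho=\beta+i\gamma$ of the Riemann zeta function with $0<\gamma\le t$, and let $\theta$ be the Riemann--Siegel function. The fluctuations of the zeros are described by the function $S$ in the formula
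\begin{equation}\label{eq:N}
N(t)=\frac1\pi\theta(t)+1+S(t).
\end{equation}
When $t$ is not the ordinate of a zero, $\pi S(t)=\Im\log\zeta(\frac12+it)$, where the logarithm is continued horizontally from $+\infty$.

Let $\tau$ be uniformly distributed on $[T,2T]$. By Selberg's Central Limit Theorem \cite{selberg}, the typical size of $\log\zeta(\frac12+i\tau)$ is $\sqrt{\log\log T}$. Much larger values occur within distance one of $\tau$. Fyodorov, Hiary and Keating \cite{FHK} conjectured that
$$\max_{0\le h\le1}\log|\zeta(\tfrac12+i\tau+ih)|-m_T,\qquad\text{where}\quad m_T:=\log\log T-\tfrac34\log\log\log T,$$
converges in law. The leading term was obtained by Najnudel \cite{najnudel} under the Riemann Hypothesis, and unconditionally by Arguin--Belius--Bourgade--Radziwi\l\l--Soundararajan \cite{ABBRS}. Harper \cite{harper:max} obtained the second term in the upper bound, and Arguin--Bourgade--Radziwi\l\l\ \cite{ABR1,ABR2} proved tightness. See \cite{harper:survey} for a survey and \cite{ouimet} for recent work off the critical line.

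The goal of this article is to treat the imaginary part of $\log\zeta$. The same centering $m_T$ is expected, because for random unitary matrices Chhaibi--Madaule--Najnudel \cite{CMN} proved the corresponding statement for both the real and the imaginary part. For the zeta function, the best result we know of is the leading term $(1+o(1))\log\log T$, proved in \cite{najnudel} under the Riemann Hypothesis. Our first result is the following.

\begin{mainthm}[Maximum in short intervals]\label{thm:max}
We have
$$\lim_{y\to\infty}\ \limsup_{T\to\infty}\ \PP\Big(\Big|\sup_{0\le h\le1}\pi S(\tau+h)-m_T\Big|>y\Big)=0.$$
The same is true with $-S$ in place of $S$.
\end{mainthm}

In terms of zeros, the theorem says that in a typical unit interval at height $T$, the largest distance between an ordinate and the position predicted for it by \eqref{eq:N} is $(2m_T+O(1))/\log T$. We do not address convergence in law.

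The main difficulty is the following. Large values of $|\zeta|$ are controlled by its moments, but large values of $S$ are not. The function $\pi S$ is the sum of a random walk with $n\approx\log\log T$ steps, built from the primes, and of a singular term, which depends on the nearby zeros on and off the critical line. A loss of order $\log n$ in the treatment of this term would already destroy the second term of $m_T$.

We use an idea of Dinh--Kaufmann--Wu \cite{DKW,DKW:coeff}, who met a singular term of this kind for products of random matrices. They decompose the space according to the level sets of the singular term and estimate every level jointly with the main sum, by means of target functions. The mass of a level decays exponentially, whereas the price for localizing to it has an arbitrarily small exponential rate. So the levels can be summed at a bounded cost. In their setting, the joint estimates come from a spectral gap. Here we construct level sets $\oT_k\subset[T,2T+2]$ and prove the following two facts, where $A=k^4$.
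\begin{enumerate}
\item On $\oT_k$, the singular term is at most $(\frac12+O(\ep))A$. This follows from the explicit formula, applied to a function whose real part majorizes a step function in a whole strip.
\item The mass of $\oT_k$ is at most $e^{-(4/3-O(\ep))A}$, even in the presence of a weight which prescribes the path of the random walk. This is a weighted form of Ingham's density theorem, in which the powers of $\log T$ are replaced by $e^{O(k)}$.
\end{enumerate}
Hence, the singular term has exponential moments of all orders below $\frac43/\frac12=\frac83$. The constants matter, because Theorem \ref{thm:max} requires an order larger than $2$. The same two facts give our second result.

\begin{mainthm}[Exponential moments]\label{thm:moments}
For every real $\lambda$ with $|\lambda|<8/3$, there is a constant $C>1$ such that, for all large $T$,
$$C^{-1}(\log T)^{\lambda^2/4}\le\frac1T\int_T^{2T}e^{\lambda\pi S(t)}\dd t\le C(\log T)^{\lambda^2/4}.$$
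The lower bound holds for every real $\lambda$.
\end{mainthm}

This is the order of magnitude predicted by the model of Keating--Snaith \cite{KS}. Najnudel \cite{najnudel:moments} proved the upper bound $(\log T)^{\lambda^2/4+\ep}$ for all $\lambda$ under the Riemann Hypothesis. The unconditional estimates known to us are restricted to small $|\lambda|$, see Inoue--Li \cite{inoue-li}.

Several other ideas are borrowed. Choosing the distance to the critical line in terms of the nearby zeros goes back to Selberg \cite{selberg}. Majorants of exponential type were used to bound $S$ under the Riemann Hypothesis in \cite{GG,CCM}. Splitting the primes into ranges and stopping at the first atypical range comes from \cite{sound,harper:moments,HRS}. The barrier method is due to Bramson \cite{bramson}. Encoding barrier events by Dirichlet polynomials, and combining them with the twisted fourth moment, is due to \cite{ABR1,ABR2}.

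\medskip
\noindent\textbf{Notations.} Set $\ell:=\log T$ and $n:=\lfloor\log\ell\rfloor$. We first fix $0<\ep\le1/100$. We then take an integer $r$ large in terms of $\ep$, and finally $T$ large in terms of $r$. The constants $C$ and those implied by $\lesssim$, $\gtrsim$, $\asymp$, $O(\cdot)$ may depend on $\ep$, but never on $T$, and on $r$ only when this is indicated. We write $\PP$ and $\E$ for the probability and the expectation with respect to $\tau$, and
$$\lp\varphi\rp:=\frac1T\int_T^{2T+2}\varphi(t)\dd t.$$
Thus, $\E\varphi(\tau+h)\le\lp\varphi\rp$ for $\varphi\ge0$ and $0\le h\le2$. The letter $p$ denotes a prime, and $\widehat f(\xi):=\int f(x)e^{-ix\xi}\dd x$.

\section{Preliminary results}

\subsection{The random model}

Let the $X(p)$ be independent and uniformly distributed on the unit circle, and extend $X$ to a completely multiplicative function. We write $\EE$ and $\|\cdot\|_q$ for the corresponding expectation and norms. Put $X_t(m):=m^{-it}$. For a function $P$ of $X$, we set $P(t):=P(X_t)$ and $P^h(X):=P(XX_h)$. The translate $P^h$ has the same law as $P$, and $P^h(t)=P(t+h)$.

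A \emph{polynomial} is a finite linear combination of the functions $X(a)\overline{X(b)}$. It has \emph{length} at most $y_1y_2$ if only $a\le y_1$ and $b\le y_2$ occur. The length is submultiplicative. The distinct frequencies $\log(a/b)$ of a polynomial of length at most $L$ are $1/L$-separated, so we have the following mean value theorem.

\begin{lemma}[\cite{MV}]\label{lemma:MV}
If $P$ has length at most $L$, then $\int_I|P(t)|^2\dd t=(|I|+O(L))\,\EE|P|^2$ for every bounded interval $I$.
\end{lemma}

We say that $Z$ has \emph{size} at most $v$ if $Z=\sum_pZ_p$ is a finite sum, each $Z_p$ is a centered function of $X(p)$, and $\sum\|Z_p\|_\infty^2\le v^2$. By Hoeffding's inequality, we then have
\begin{equation}\label{eq:hoeffding}
\|Z\|_q\lesssim v\sqrt q\qquad\text{and}\qquad\EE e^{q|Z|}\le4e^{q^2v^2}\qquad\text{for } q\ge1.
\end{equation}

Let $x_0:=1$ and, for $j\ge1$, let $x_j:=\exp(e^j)$ and $I_j:=\{p:\ x_{j-1}<p\le x_j\}$. Define
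$$Y_j:=\Im\sum_{p\in I_j}\Big(\frac{X(p)}{\sqrt p}+\frac{X(p)^2}{2p}\Big)\qquad\text{and}\qquad W_J:=\sum_{1\le j\le J}Y_j.$$
In particular, $W_J=0$ for $J\le0$. The $Y_j$ are independent. Each one has size $O(1)$ and length at most $x_j^4$. Note that $x_{n-k}\le T^{e^{-k}}$.

\subsection{The twisted fourth moment}

For $x\ge2$ and small complex $\alpha$, put
$$\zeta_{\le x}(\alpha):=\prod_{p\le x}\big(1-X(p)p^{-1/2-\alpha}\big)^{-1}.$$

\begin{lemma}\label{lemma:fourth}
Let $2\le x\le T$ and let $P$ be a polynomial of length at most $T^{1/100}$ which involves only the primes $p\le x$. Then,
$$\frac1T\int_{2T/3}^{3T}|\zeta(\tfrac12+it)|^4|P(t)|^2\dd t\lesssim\Big(\frac{\ell}{\log x}\Big)^4\max_{|\alpha|\le81/\ell}\EE\big(|\zeta_{\le x}(\alpha)|^4|P|^2\big)+T^{-1/10}\,\EE|P|^2.$$
\end{lemma}

\begin{proof}
Fix a smooth function $w\ge0$ supported by $[1/2,4]$ and equal to $1$ on $[2/3,3]$. We use the theorem of Hughes--Young \cite[Theorem 1]{HY}. For coprime $a,b$ with $ab\le T^{1/10}$ and $\alpha_1,\dots,\alpha_4=O(1/\ell)$, it gives
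\begin{multline*}
\int\Big(\frac ab\Big)^{-it}\prod_{\nu=1,2}\zeta(\tfrac12+\alpha_\nu+it)\prod_{\nu=3,4}\zeta(\tfrac12+\alpha_\nu-it)\,w(t/T)\dd t\\
=\sum_{\alpha'}\mathcal Z_{\alpha'}(a,b)\int\Big(\frac t{2\pi}\Big)^{\frac12\sum_\nu(\alpha'_\nu-\alpha_\nu)}w(t/T)\dd t+O\big(T^{4/5}(ab)^{7/8}\big).
\end{multline*}
Here, $\alpha'$ runs over six quadruples, each obtained from $(\alpha_\nu)$ by a permutation and changes of signs, and $\mathcal Z_\alpha(a,b)$ is the meromorphic continuation of $\sum_{am_1m_2=bm_3m_4}\prod_\nu m_\nu^{-1/2-\alpha_\nu}$.

Let $\zeta_{>x}(s):=\zeta(s)\prod_{p\le x}(1-p^{-s})$. When $ab$ has no prime factor larger than $x$, the Euler product of the last sum shows that $\mathcal Z_\alpha(a,b)$ equals
$$\EE\Big(X(a)\overline{X(b)}\,\zeta_{\le x}(\alpha_1)\zeta_{\le x}(\alpha_2)\overline{\zeta_{\le x}(\bar\alpha_3)\zeta_{\le x}(\bar\alpha_4)}\Big)\cdot\frac{\prod_{\nu\le2<\nu'}\zeta_{>x}(1+\alpha_\nu+\alpha_{\nu'})}{\zeta_{>x}(2+\alpha_1+\dots+\alpha_4)}.$$
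By the maximum principle, it suffices to bound the shifted integral against $|P|^2$ when $|\alpha_\nu|=3^\nu/\ell$. In this case, Mertens' theorem shows that the last quotient is $\lesssim(\ell/\log x)^4$ for each $\alpha'$. The expansion of $|P|^2$ involves only $a,b\le T^{1/100}$, and its coefficients are bounded by $\EE|P|^2$. We sum over this expansion and apply H\"older's inequality to the resulting expectations. The lemma follows.
\end{proof}

\subsection{Gaussian random walks}

Put $g_\delta(y):=(\delta\sqrt\pi)^{-1}e^{-y^2/\delta^2}$ and $g:=g_1$. Let $(G_s)_{s\ge0}$ be the random walk starting from $0$ whose steps have density $g$. Let $\mathfrak b_m(a)$ be the probability that $G_s\le0$ for all $s\le m$ and $G_m\ge-a$. The classical ballot estimates, see e.g.\ \cite{AR,AS}, say that
\begin{equation}\label{eq:ballot}
\mathfrak b_m(a)\lesssim a^2(m+1)^{-3/2}\quad\text{for } a\ge1,\qquad\mathfrak b_m(1)\gtrsim(m+1)^{-3/2}.
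\end{equation}

\begin{lemma}\label{lemma:ballot}
Let $a,m\ge1$ and $a_s:=a+10\log(1+\min(s,m-s))$. The probability that $G_s\le a_s$ for all $s\le m$ and $G_m\ge-a$ is $\lesssim a^4m^{-3/2}$.
\end{lemma}

\begin{proof}
Suppose that this event occurs and that the maximum of $G$ on $[0,m]$ is attained at $s$. The two independent walks $(G_{s-u}-G_s)_{u\le s}$ and $(G_{s+u}-G_s)_{u\le m-s}$ then stay non-positive and end above $-2a_s$. By \eqref{eq:ballot}, the probability is $\lesssim\sum_sa_s^4(s+1)^{-3/2}(m-s+1)^{-3/2}\lesssim a^4m^{-3/2}$.
\end{proof}

\section{The singular term}

In this section, we compare $\pi S(t)$ with a sum over primes, assuming that the zeros near height $t$ lie within distance $A/\ell$ of the critical line. We write $z=x+iy$.

\begin{lemma}\label{lemma:majorant}
There are constants $D,C_0\ge1$ and an entire function $F$, real on $\R$, such that, with $f:=F|_\R-\one_{(-\infty,0]}$ and $V:=-F'$,
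\begin{enumerate}
\item $\Re F(z)\ge\one_{x\le0}$ whenever $|y|\le1$ or $|x|\ge C_0e^{D|y|}$;
\item $|f(x)|\lesssim(1+x^2)^{-1}$ and $\int f\le1+3\ep$;
\item $|V(z)|\lesssim e^{D|y|}(1+|x|)^{-3}$, $\widehat V$ is supported by $[-D,D]$, and $\widehat V(\xi)=1+O(|\xi|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|y|<1$, the number $q:=e^{\pi z/2}$ has positive real part. Define
$$F_0(z):=1-\frac2\pi\arctan q+\frac q{1+q^2}.$$
The number $1-|q|^2+2i\Re q$ has modulus $|1+q^2|$. Let $\varphi\in(0,\pi)$ be its argument. Then,
$$2\Re\arctan q=\varphi\qquad\text{and}\qquad\Re\frac q{1+q^2}=\frac{(1+|q|^2)\Re q}{|1+q^2|^2}\ge\frac12\sin\varphi.$$
So $\Re F_0\ge1-\varphi/\pi+\frac12\sin\varphi\ge0$. When $x\le0$, we have $\varphi\le\pi/2$ and hence $\Re F_0\ge1$. On $\R\setminus\{0\}$, the function $F_0-\one_{x\le0}$ is the sum of an odd function and of $1/(2\cosh(\pi x/2))$, so its integral is $1$.

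Put $F_1(z):=F_0(z/(1+\ep))+\ep/(z^2+4)$. The integral of $F_1-\one_{x\le0}$ on $\R$ is at most $1+3\ep$. For $|y|\le1$, we have $\Re F_1(z)-\one_{x\le0}\gtrsim(1+x^2)^{-1}$ and $|F_1'(z)|\lesssim(1+|x|)^{-3}$. Hence,
$$|F_1(z-s)-F_1(z)|\lesssim|s|(1+|s|)^3(1+|x|)^{-3}\qquad\text{for } s\in\R,\ |y|\le1.$$
Fix an even real function $\vartheta$ of integral $1$ such that $\widehat\vartheta$ is smooth and supported by $[-1,1]$. It is entire and $|\vartheta(z)|\lesssim e^{|y|}(1+|z|)^{-6}$. Let $\vartheta_D(z):=D\vartheta(Dz)$ and $F:=F_1*\vartheta_D$. With constants independent of $D\ge1$, we have
\begin{align*}
|F(z)-F_1(z)|&=\Big|\int\big(F_1(z-s)-F_1(z)\big)\vartheta_D(s)\dd s\Big|\lesssim D^{-1}(1+|x|)^{-3}&&\text{for } |y|\le1,\\
|F(z)-F_1(x)|&=\Big|\int\big(F_1(x-s)-F_1(x)\big)\vartheta_D(s+iy)\dd s\Big|\lesssim e^{D|y|}(1+|x|)^{-3}&&\text{for all } z.
\end{align*}
This gives (1) when $D$ and $C_0$ are large. Since $\vartheta$ is even, $\int_\R(F-F_1)=0$ and (2) follows. Finally, (3) follows from $V=-F_1'*\vartheta_D$ and $\widehat V(\xi)=1-i\xi\widehat f(\xi)$.
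\end{proof}

Let $\Lambda$ be the von Mangoldt function. The polynomials
$$\Sigma_A^\pm:=\Im\sum_{m\ge2}\frac{\Lambda(m)}{\log m}\,\widehat V\Big(\pm\frac{A\log m}\ell\Big)\frac{X(m)}{\sqrt m}$$
involve only integers $m\le T^{D/A}$. For a zero $\rho=\beta+i\gamma$, put $a_\rho:=(\beta-\frac12)\ell$.

\begin{proposition}\label{prop:pointwise}
There is a constant $A_0$ with the following property. Let $A_0\le A\le\ell$ and let $t\in[T,3T]$ not be an ordinate. Assume that every zero with $a_\rho>A$ satisfies $|\gamma-t|\ell\ge e^{\ep a_\rho/2}$. Then,
$$\Sigma_A^-(t)-(\tfrac12+2\ep)A\le\pi S(t)\le\Sigma_A^+(t)+(\tfrac12+2\ep)A.$$
\end{proposition}

\begin{proof}
Put $b:=\ell/A\ge1$, $V_b(u):=bV(bu)$ and $z_\rho:=b(\gamma-t)-ia_\rho/A$. We use Selberg's convolution formula, see \cite[Lemma 5]{tsang}. It is obtained by moving the line of integration to $\Re s=2$, along the horizontal cuts issued from the zeros and from the pole, and it reads
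\begin{multline*}
\int_\R\log\zeta(\tfrac12+it+iu)V_b(u)\dd u=\sum_{m\ge2}\frac{\Lambda(m)}{\log m}\,\frac{\widehat V(b^{-1}\log m)}{m^{1/2+it}}\\
+2\pi\sum_{\beta>1/2}\int_0^{\beta-1/2}V_b(\gamma-t-iv)\dd v-2\pi\int_0^{1/2}V_b(-t-iv)\dd v.
\end{multline*}
The last term is $O(1)$ if $A\ge D$. The integral associated with $\rho$ equals $-i(F(z_\rho)-F(\Re z_\rho))$. Extend $S$ to an odd function. Taking imaginary parts and using the symmetry $\rho\mapsto1-\bar\rho$, we get
$$\pi\int S(t+u)V_b(u)\dd u=\Sigma_A^+(t)-\pi\sum_\rho\big(\Re F(z_\rho)-F(\Re z_\rho)\big)+O(1),$$
where the sum is over all non-trivial zeros. We integrate by parts on each half-line and use \eqref{eq:N}. The left hand side becomes
$$\pi S(t)+\pi\sum_\rho f(\Re z_\rho)-\int f(bu)\theta'(t+u)\dd u+O(1).$$
Since $\theta'(t+u)=\ell/2+O(\log(2+|u|))$, we obtain
$$\pi S(t)=\Sigma_A^+(t)+\frac A2\int f-\pi\sum_\rho\big(\Re F(z_\rho)-\one_{\gamma\le t}\big)+O(1).$$
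Suppose that $z_\rho=x+iy$ with $|y|>1$. The hypothesis, applied to $\rho$ or $1-\bar\rho$, gives $|x|\ge A^{-1}e^{\ep A|y|/2}\ge C_0e^{D|y|}$ if $A_0$ is large. So all the terms of the last sum are non-negative by Lemma \ref{lemma:majorant}, and the upper bound follows. For the lower bound, we replace $F(z)$ by $1-F(-z)$. This changes $\widehat V(\xi)$ into $\widehat V(-\xi)$ and reverses the signs of $\int f$ and of the terms of the sum.
\end{proof}

\section{Admissible weights and level sets}

We now introduce the weights which will be used as targets.

\begin{definition}\rm
Let $k\ge r$. An \emph{admissible weight of level $k$} is a function
$$\oQ=\prod_{1\le j\le n-k}|Q_j|^2,$$
where $Q_j\not\equiv0$ is a polynomial of total degree at most $d_j:=e^{(n-j)/4}$ in the variables $X(p),\overline{X(p)}$ with $p\in I_j$. For $k\ge n$, this means that $\oQ=1$.
\end{definition}

This class is invariant under the translations $\oQ\mapsto\oQ^h$. Since $r$ is large, $\prod Q_j$ has length at most $\prod x_j^{2d_j}\le T^{\ep/10}$. Denote by $\|\cdot\|_{q,\oQ}$ the $L^q$ norm for the probability measure with density $\oQ/\EE\oQ$. For this measure, the blocks $I_j$ remain independent, and the $X(p)$ outside the first $n-k$ blocks keep their joint law.

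\begin{lemma}\label{lemma:tilt}
Let $\oQ$ be admissible of level $k$ and let $Z$ depend only on the primes of $I_j$, with $j\le n-k$. Then, $\|Z\|_{q,\oQ}\le e^2\|Z\|_{q(d_j+1)}$ for $q\ge1$.
\end{lemma}

\begin{proof}
The hypercontractivity of the Poisson semigroup on the circle \cite{weissler} passes to products. It gives $\|Q\|_s\le(s-1)^{d/2}\|Q\|_2$ for $s\ge2$ and every polynomial $Q$ of total degree at most $d$. Hence, $\||Q_j|^2\|_{1+1/d_j}\le e^2\,\EE|Q_j|^2$. We conclude by H\"older's inequality.
\end{proof}

We now construct the level sets. Define
$$\oN_j(t):=\sup_{|h|\le e^{-j}}\big(|Y_j(t+h)|+e^{-j}|Y_j'(t+h)|\big).$$
Let $K$ be the smallest integer with $K^4\ge\ell/2$. For $r\le k\le K$, let $\oB_k$ be the set of $t\in[T,2T+2]$ which satisfy at least one of the following conditions:
\begin{enumerate}
\item[(a)] there is a zero with $k^4<a_\rho\le(k+1)^4$ and $|\gamma-t|\ell\le e^{\ep k^4}$;
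\item[(b)] $|\Sigma^\pm_{k^4}(t)-W_{n-k}(t)|>\ep k^4$ for one of the two signs;
\item[(c)] $k<n$ and $\oN_{n-k}(t)>k^4$.
\end{enumerate}
The set $\oB_K$ is empty, because $a_\rho<\ell/2$, $K>n$ and $\Sigma^\pm_{K^4}=O(1)$. Let $k(t)$ be the smallest $k\ge r$ such that $t\notin\oB_k\cup\dots\cup\oB_K$, and put
$$\oT_k:=\{t:\ k(t)=k\}.$$
These sets form a partition of $[T,2T+2]$. From now on, we ignore the finitely many $t$ which are ordinates. The following proposition is the key point of the article.

\begin{proposition}\label{prop:levels}
\begin{enumerate}
\item If $t\in\oT_k$, then $|\pi S(t)-W_{n-k}(t)|\le(\frac12+3\ep)k^4$, and $\oN_j(t)\le(n-j)^4$ for $1\le j\le n-k$.
\item If $k>r$ and $\oQ$ is admissible of level $k$, then $\lp\oQ\one_{\oT_k}\rp\le e^{-(4/3-8\ep)k^4}\,\EE\oQ$.
\end{enumerate}
\end{proposition}

For the proof, we estimate the three parts of $\oB_k$ separately.

\begin{lemma}\label{lemma:c}
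Let $1\le j\le n-r$, let $1\le q\le(n-j)^4$ be an integer and let $\oQ$ be admissible of level $n-j+1$. Then, $\lp\oQ\one_{\oN_j>q}\rp\le(C/q)^q\,\EE\oQ$.
\end{lemma}

\begin{proof}
We have $\oN_j(t)\lesssim\sum_{s=0}^2e^j\int_{|h|\le e^{-j}}e^{-js}|Y_j^{(s)}(t+h)|\dd h$. Each $e^{-js}Y_j^{(s)}$ is a polynomial of size $O(1)$, independent of $\oQ$, whose $q$-th power has length at most $x_j^{4q}\le T^{1/2}$. So Minkowski's inequality, Lemma \ref{lemma:MV} and \eqref{eq:hoeffding} give $\lp\oQ\oN_j^{2q}\rp\le(Cq)^q\,\EE\oQ$. We conclude by Markov's inequality.
\end{proof}

In the next three lemmas, $r\le k<K$, $A:=k^4$, and $\oQ$ is an admissible weight of level $k+1$, normalized so that $\EE\oQ=1$.

\begin{lemma}\label{lemma:b}
We have $\lp\oQ\one_{\rm(b)}\rp\le e^{-2A}$.
\end{lemma}

\begin{proof}
The cubes and higher powers of primes contribute $O(1)$ to $\Sigma_A^\pm$. Let $R$ be the polynomial $\Sigma_A^\pm-W_{n-k}$ without these terms. It has length at most $T^{2D/A}$. Since $\widehat V(\xi)=1+O(|\xi|)$, the part of $R$ coming from $I_j$ has size $\lesssim Ae^{j-n}$ for $j<n-k$. The rest of $R$ is independent of $\oQ$ and has size $\lesssim\sqrt k$ by Mertens' theorem. Take $q:=\lfloor A/(4D)\rfloor$. By Lemma \ref{lemma:tilt} and \eqref{eq:hoeffding},
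$$\|R\|_{2q,\oQ}\lesssim\sum_{1\le j<n-k}Ae^{j-n}\sqrt{qd_j}+\sqrt{qk}\lesssim\sqrt{qk}.$$
As $R^q$ has length at most $T^{1/2}$, Lemma \ref{lemma:MV} and Markov's inequality give
$$\lp\oQ\one_{|R|>\ep A/2}\rp\le(Cqk/A^2)^q\le(Ck^{-3})^q.$$
This is smaller than $e^{-3A}$ because $k\ge r$ is large.
\end{proof}

In order to detect zeros, we need a mollifier. Assume that $k\le n-2$ and put $x:=x_{n-k-1}$. Let $\mu$ be the M\"obius function. For $j<n-k$, let $M_j:=\sum\mu(m)X(m)m^{-1/2}$, where $m$ runs over the products of at most $L_j:=\lfloor e^{(n-j)/2}\rfloor$ primes of $I_j$. The polynomial $M:=\prod_{j<n-k}M_j$ has length at most $T^{\ep/10}$. In particular, $|M|\le T^{\ep/10}$.

\begin{lemma}\label{lemma:mollifier}
We have $\|\zeta_{\le x}(0)M-1\|_{2,\oQ}\lesssim\exp(-e^{k/3})$, and $\|\zeta_{\le x}(\alpha)M\|_{4,\oQ}\lesssim1$ for $|\alpha|\le81/\ell$.
\end{lemma}

\begin{proof}
Let $\zeta_j(\alpha)$ be the factor of $\zeta_{\le x}(\alpha)$ corresponding to $I_j$. By Cauchy's formula,
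$$\zeta_j(0)^{-1}-M_j=\frac1{2\pi i}\int_{|z|=2}\ \prod_{p\in I_j}\Big(1-\frac{zX(p)}{\sqrt p}\Big)\frac{\dd z}{z^{L_j+1}(z-1)}.$$
Using $|1-u|\le e^{-\Re u+|u|^2/2}$ and \eqref{eq:hoeffding}, we see that the product has $L^q$ norm at most $e^{Cq}$. The same holds for $\zeta_j(0)$, whose logarithm has size $O(1)$. Therefore, $\|\zeta_j(0)M_j-1\|_q\le e^{Cq}2^{-L_j}$. Also, $\log(\zeta_j(\alpha)/\zeta_j(0))$ has size $\lesssim e^{j-n}$. So Lemma \ref{lemma:tilt} and \eqref{eq:hoeffding} give
$$\|\zeta_j(0)M_j-1\|_{8,\oQ}\le\exp(-e^{(n-j)/3})\qquad\text{and}\qquad\|\zeta_j(\alpha)/\zeta_j(0)-1\|_{8,\oQ}\lesssim e^{(j-n)/2}.$$
Hence, $\|\zeta_j(\alpha)M_j-1\|_{4,\oQ}\lesssim e^{(j-n)/2}$. Both assertions now follow from the inequality $\|\prod(1+Z_j)-1\|_q\le\prod(1+\|Z_j\|_q)-1$, which holds for independent $Z_j$.
\end{proof}

\begin{lemma}\label{lemma:a}
We have $\lp\oQ\one_{\rm(a)}\rp\le e^{-(4/3-6\ep)A}$.
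\end{lemma}

\begin{proof}
\textbf{Case 1.} $k\ge n-1$. Here, $\oQ=1$. By Ingham's theorem \cite[Theorem 9.19(B)]{titchmarsh}, uniformly for $\frac12\le\sigma\le1$, the number of zeros with $\beta>\sigma$ and $0<\gamma\le4T$ is
$$\lesssim T^{3(1-\sigma)/(2-\sigma)}\ell^5\le T^{1-\frac43(\sigma-\frac12)}\ell^5.$$
So $\lp\one_{\rm(a)}\rp\lesssim\ell^4e^{-(4/3-\ep)A}$. This is enough because $\ell\lesssim e^k$.

\medskip\noindent
\textbf{Case 2.} $k\le n-2$. Let $M^*:=\sum\mu(m)X(m)m^{-1/2}$, where $m\le T^{1-\ep}$ runs over the integers without prime factors $\le x$. For a polynomial $P=\sum b(m)X(m)m^{-1/2}$, write $\widetilde P(s):=\sum b(m)m^{-s}$, so that $P(t)=\widetilde P(\frac12+it)$. Consider
$$U(s):=\zeta(s)\widetilde M(s)\widetilde M^*(s)=\sum_mc(m)m^{-s}.$$
For $m\le T^{1-\ep}$, the number $c(m)$ is also the coefficient of $X(m)m^{-1/2}$ in $\zeta_{\le x}(0)M$. Fix a smooth even function $\phi$, equal to $1$ on $[0,1-2\ep]$ and to $0$ on $[1-\ep,\infty)$, and put
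$$B:=\sum_mc(m)\,\phi\Big(\frac{\log m}\ell\Big)\frac{X(m)}{\sqrt m},\qquad Z(t):=|B(t)-1|+e^{-(1-2\ep)A}\,|U(\tfrac12+it)|.$$

We first show that
\begin{equation}\label{eq:Z}
\frac1T\int_{2T/3}^{3T}\oQ(t)Z(t)^{4/3}\dd t\lesssim e^{2k}e^{-\frac43(1-2\ep)A}.
\end{equation}
By Fourier inversion, $B-1=\frac1{2\pi}\int\widehat\phi(y)\big((\zeta_{\le x}(0)M)^{y/\ell}-1\big)\dd y$, where the exponent denotes a translate. Applying Lemma \ref{lemma:mollifier} to the translates of $\oQ$, we get $\|B-1\|_{2,\oQ}\lesssim\exp(-e^{k/3})$. By Lemma \ref{lemma:MV}, the contribution of $B-1$ to \eqref{eq:Z} is acceptable. Next, Lemmas \ref{lemma:fourth} and \ref{lemma:mollifier}, with $P=M^2\prod Q_j$, give
$$\frac1T\int_{2T/3}^{3T}\oQ(t)\,|\zeta(\tfrac12+it)M(t)|^4\dd t\lesssim e^{4k}.$$
Since $M^*$ is independent of $\oQ$, Lemma \ref{lemma:MV} gives
$$\frac1T\int_{2T/3}^{3T}\oQ(t)\,|M^*(t)|^2\dd t\lesssim\prod_{x<p\le T}\Big(1+\frac1p\Big)\lesssim e^k.$$
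H\"older's inequality with exponents $3$ and $3/2$ now yields \eqref{eq:Z}.

Assume that $t$ satisfies (a) with a zero $\rho$, and put $H:=e^{\ep A}=T^{o(1)}$. Then, $1\le a_\rho\le H$ and $|\gamma-t|\ell\le H$. With $\Phi(z):=-z^{-1}\int_0^\infty\phi'(y)e^{zy}\dd y$, Laplace inversion gives
$$\widetilde B(\rho)=\frac1{2\pi i}\int_{\Re z=\ell}U(\rho+z/\ell)\,\Phi(z)\dd z.$$
We move the line to $\Re z=-a_\rho$, where $|\Phi(z)|\lesssim e^{-(1-2\ep)A}|z|^{-2}$. There is no pole at $z=0$, because $U(\rho)=0$. The pole of $\zeta$ contributes $O(1/T)$, by the rapid decay of $\Phi$ on vertical lines. On the other hand, $\widetilde B(\rho)-1$ is the Poisson integral of the values of $\widetilde B-1$ on the critical line. After recentering both integrals at $t$, we obtain
$$1\le|\widetilde B(\rho)|+|\widetilde B(\rho)-1|\lesssim H^2\int_\R\frac{Z(t+y/\ell)}{1+y^2}\dd y+\frac1T.$$
For $|y|>T$, the trivial bounds for $B$ and $MM^*$ and the bound $|\zeta(\frac12+iv)|\lesssim(1+|v|)^{1/4}$ give $Z(t+y/\ell)\lesssim T^{1/2}|y|^{1/4}$. This range contributes $O(H^2T^{-1/4})=o(1)$. By Jensen's inequality, we deduce that
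$$\one_{\rm(a)}(t)\lesssim H^{8/3}\int_{|y|\le T}\frac{Z(t+y/\ell)^{4/3}}{1+y^2}\dd y.$$
We integrate this against $\oQ$ and apply \eqref{eq:Z} to the translates of $\oQ$. This gives $\lp\oQ\one_{\rm(a)}\rp\lesssim e^{2k}e^{-(4/3-16\ep/3)A}$. The lemma follows since $k\ge r$ is large.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:levels}]
If $t\in\oT_k$, conditions (a), (b) and (c) fail at all levels from $k$ to $K$. The failure of (a) at these levels gives the hypothesis of Proposition \ref{prop:pointwise} with $A=k^4$, and (1) follows. For $k>r$, we have $\oT_k\subset\oB_{k-1}$. So Lemmas \ref{lemma:c}, \ref{lemma:b} and \ref{lemma:a} give $\lp\oQ\one_{\oT_k}\rp\le3e^{-(4/3-6\ep)(k-1)^4}\EE\oQ$, which implies (2).
\end{proof}

For the lower bounds, we will use the following consequence.

\begin{corollary}\label{cor:typical}
Let $\oQ$ be admissible of level $r$, with $\EE|Q_j|^4\le e^{3(n-j)^2}(\EE|Q_j|^2)^2$ for all $j$. Then, $\lp\oQ(1-\one_{\oT_r})\rp\le e^{-r}\,\EE\oQ$.
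\end{corollary}

\begin{proof}
For $k>r$, write $\oQ=\oQ'\oQ''$, where $\oQ'$ contains the factors with $j\le n-k$. By the Cauchy--Schwarz inequality, Proposition \ref{prop:levels} and Lemma \ref{lemma:MV},
$$\lp\oQ\one_{\oT_k}\rp^2\le\lp\oQ'\one_{\oT_k}\rp\,\lp\oQ'(\oQ'')^2\rp\le2e^{-k^4+k^3}(\EE\oQ)^2.$$
It remains to take square roots and to sum over $k$.
\end{proof}

\section{The maximum in short intervals}

In this section, we prove Theorem \ref{thm:max}. We take $\ep=1/100$ and only consider $S$. For $-S$, it suffices to replace $Y_j$ by $-Y_j$ throughout the section.

\subsection{Comparison with a Gaussian walk}

For $r<j\le n-r$, put $\nu_j:=\min(j,n-j)\ge r$. Note that $\sum_j\nu_j^{-2}\lesssim1/r$. The next lemma provides polynomial substitutes for the Dirac mass.

\begin{lemma}\label{lemma:kernel}
For $r<j\le n-r$ and $\nu:=\nu_j$, there is a function $\kappa_j$ on $\R$, which is the square of a real polynomial of degree at most $\nu^{50}$, with the following properties.
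\begin{enumerate}
\item $\int_{|y|\le\nu^{-2}}\kappa_j(y)\dd y\ge1-\nu^{-2}$.
\item For $|c|\le2\nu^4$, we have $\EE\kappa_j(Y_j-c)=(1+O(\nu^{-2}))g(c)$, as well as
$$\EE\big((Y_j-c)^2\kappa_j(Y_j-c)\big)\le\nu^{-4}g(c)\qquad\text{and}\qquad\EE\big(\kappa_j(Y_j-c)^2\big)\le\nu^{20}.$$
\item For $|c|,|c'|\le\nu$ and $e^{-j}\nu^4\le|h|\le1$,
$$\EE\big(\kappa_j(Y_j-c)\kappa_j(Y_j^h-c')\big)=(1+O(\nu^{-2}))g(c)g(c').$$
\item For $|c|\le\nu$ and every $h$,
$$\int_{|c'|\le\nu}\EE\big(\kappa_j(Y_j-c)\kappa_j(Y_j^h-c')\big)\dd c'\le(1+O(\nu^{-2}))g(c).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta:=\nu^{-10}$, $d:=\nu^{50}$ and $\kappa_j:=\chi^2/(\delta\sqrt\pi)$, where
$$\chi(y):=\frac1{\sqrt{2\pi}}\int_{|\xi|\le\nu^{10}}\ \sum_{s<d}\frac{(i\xi y/\delta)^s}{s!}\,e^{-\xi^2/2}\dd\xi.$$
The polynomial $\chi$ is real, and Taylor's formula gives
$$\big|\chi(y)-e^{-y^2/(2\delta^2)}\big|\le e^{-\nu^{20}/2}+(\nu^{20}|y|)^d/d!.$$
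This implies (1). For $|c|\le2\nu^4$, we have $\|Y_j-c\|_{4d}\lesssim\nu^{25}$ by \eqref{eq:hoeffding}, and hence
$$\|\kappa_j(Y_j-c)-g_\delta(Y_j-c)\|_2\le e^{-\nu^{19}}.$$
Since $g(c)\gtrsim e^{-4\nu^8}$, replacing $\kappa_j$ by $g_\delta$ in (2), (3) and (4) only causes negligible errors.

Let $|h|\le1$. We expand the factor of each prime to second order and use the Prime Number Theorem with its classical error term. For some constant $c_1>0$, this gives
$$\EE e^{i\xi Y_j+i\xi'Y_j^h}=e^{-(\xi^2+\xi'^2+2\varrho\xi\xi')/4}+O\big((1+|\xi|+|\xi'|)^4\exp(-c_1e^{j/2})\big),$$
where $\varrho:=\int_{e^{j-1}}^{e^j}\cos(hu)u^{-1}\dd u$. Recall that $\nu\le j$. By Fourier inversion, up to errors $O(e^{-\nu^{19}})$, the quantity $\EE g_\delta(Y_j-c)$ is the centered Gaussian density with variance $(1+\delta^2)/2$ at $c$. Likewise, $\EE\big(g_\delta(Y_j-c)g_\delta(Y_j^h-c')\big)$ is the centered Gaussian density at $(c,c')$ with the same variances and with covariance $\varrho/2$. This gives the first estimate in (2). It also gives (3), because in that case $|\varrho|\lesssim e^{-j}/|h|\le\nu^{-4}$. The remaining assertions follow from $y^2g_\delta(y)\le\nu^{-6}g_\delta(y)+e^{-\nu^{13}}$, $g_\delta\le\nu^{10}/\sqrt\pi$ and $\int g_\delta=1$.
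\end{proof}

For $r<J\le n-r$ and $c=(c_j)_{r<j\le J}$ with $|c_j|\le2\nu_j^4$, the function
$$\oQ_c:=\prod_{r<j\le J}\kappa_j(Y_j-c_j)$$
is an admissible weight of level $n-J$, and
\begin{equation}\label{eq:EQ}
\EE\oQ_c=(1+O(1/r))\prod_jg(c_j).
\end{equation}
For a Borel set $\oE\subset\R^m$, put $\Gamma(\oE):=\int_\oE\prod g(c_j)\dd c$. Define also
$$\omega:=1-\frac{3\log n}{4n},\qquad\bar c_J:=\sum_{r<j\le J}(c_j-\omega),\qquad\bar Y_J:=\sum_{r<j\le J}(Y_j-\omega).$$
Then, $\omega n=m_T+O(1)$. Moreover, $W_J=W_r+\bar Y_J+\omega(J-r)$ and $|W_r|\le C_r$ for a constant $C_r$ depending only on $r$. On $\R^m$, we have the identity
\begin{equation}\label{eq:drift}
\prod g(c_j)=e^{-\omega^2m-2\omega\sum(c_j-\omega)}\prod g(c_j-\omega).
\end{equation}

\begin{lemma}\label{lemma:Gamma}
Let $1\le m\le n$, $a\ge1$ and $v\in\R$. Let $\oE\subset\R^m$ be a Borel set on which the partial sums $G_s$ of the numbers $c_j-\omega$ satisfy $G_m\ge v$ and
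$$G_s\le a+|G_m|+10\log(1+\min(s,m-s))\qquad\text{for all } s\le m.$$
Then, $\Gamma(\oE)\lesssim(a+|v|)^4e^{-m-2\omega v}$.
\end{lemma}

\begin{proof}
Since $u^{-1}\log u$ decreases for $u\ge e$, we have $e^{-\omega^2m}\le e^{-m}n^{3m/(2n)}\lesssim e^{-m}m^{3/2}$. By \eqref{eq:drift} and Lemma \ref{lemma:ballot}, the part of $\oE$ where $v+u\le G_m<v+u+1$ has measure $\lesssim(a+|v|+u)^4e^{-m-2\omega(v+u)}$. We sum over the integers $u\ge0$.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
For $y\ge1$, we have
$$\limsup_{T\to\infty}\PP\Big(\sup_{0\le h\le1}\pi S(\tau+h)>\omega n+y+1\Big)\le O(e^{-r})+O_r(y^4e^{-2y}).$$
\end{proposition}

\begin{proof}
Put $b_j:=y+10\log\nu_j$. For $r<J\le n-r$ and $v\in\R$, let $E(J,v)$ be the set of $t$ such that
$$|Y_j(t)|\le\nu_j^4\ \text{ for } r<j\le J,\qquad\bar Y_j(t)\le b_j+1\ \text{ for } r<j<J,\qquad\bar Y_J(t)\ge v.$$
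Let $\oE(J,v)$ be the set of $c$ such that $|c_j|\le2\nu_j^4$, $\bar c_j\le b_j+2$ and $\bar c_J\ge v-1$, for the same indices. By Lemma \ref{lemma:kernel}(1),
$$\one_{E(J,v)}(t)\le2\int_{\oE(J,v)}\oQ_c(t)\dd c.$$
For $r<j\le J$, we have $\nu_j\le\nu_J+\min(j-r,J-j)$. So Lemma \ref{lemma:Gamma} applies to $\oE(J,v)$ with $a=b_J+2$. Using \eqref{eq:EQ} and Lemma \ref{lemma:MV}, we get
\begin{equation}\label{eq:E1}
\lp\one_{E(J,v)}\rp\lesssim_r(b_J+|v|)^4e^{-J-2\omega v}.
\end{equation}
Using Proposition \ref{prop:levels}(2) instead of Lemma \ref{lemma:MV}, we get for $J=n-k$
\begin{equation}\label{eq:E2}
\lp\one_{E(J,v)}\one_{\oT_k}\rp\lesssim_r(b_J+|v|)^4e^{-J-2\omega v}e^{-(4/3-8\ep)k^4}.
\end{equation}
For $k=r$, this last estimate follows from \eqref{eq:E1}.

Let $\oH:=\ell^{-1}\mathbb Z\cap[0,2]$. We discard three events.

The first one is that $\tau+h\in\oT_k$ for some $h\in\oH$ and $k>n/2$. By Proposition \ref{prop:levels}(2) with $\oQ=1$, its probability is $\lesssim\ell e^{-(n/2)^4}=o(1)$.

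The second one is that $\oN_j(\tau+h)>j^4$ for some $h\in[0,2]$ and $r<j\le n/2$. For each $j$, it is enough to test $O(e^j)$ values of $h$. By Lemma \ref{lemma:c}, the probability is $O(e^{-r})$.

The third one is that, for some $h\in[0,2]$ and $r<J\le n-r$,
$$\oN_j(\tau+h)\le\nu_j^4\ \text{ for } r<j\le J\qquad\text{and}\qquad\bar Y_J(\tau+h)>b_J.$$
Choose $J$ minimal for this $h$. Let $h'$ be the point nearest to $h$ in a grid of $[0,2]$ with mesh $c_2e^{-J}\nu_J^{-4}$, where $c_2>0$ is a small absolute constant. By the definition of $\oN_j$,
$$\sum_{r<j\le J}|Y_j(\tau+h)-Y_j(\tau+h')|\le c_2\sum_{j\le J}e^{j-J}(1+J-j)^4\le1,$$
and $\tau+h'\in E(J,b_J-1)$. By \eqref{eq:E1}, the third event has probability
$$\lesssim_r\sum_J\nu_J^4\,b_J^4\,e^{-2\omega b_J}\lesssim y^4e^{-2\omega y}.$$

Assume now that none of these events occurs and that the supremum in the statement exceeds $\omega n+y+1$. Since $\pi S+\theta$ is non-decreasing and $0<\theta'\le\ell$ on $[T,3T]$, there is $h\in\oH$ with $\pi S(\tau+h)>\omega n+y$. We have $\tau+h\in\oT_k$ for some $k\le n/2$. By Proposition \ref{prop:levels}(1) and the exclusion of the second event, $\oN_j(\tau+h)\le\nu_j^4$ for $r<j\le n-k$, and
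$$\bar Y_{n-k}(\tau+h)\ge v_k:=y-(\tfrac12+3\ep)k^4-C_r.$$
As the third event is excluded, $\tau+h\in E(n-k,v_k)$. Since $|\oH|\lesssim e^n$, estimate \eqref{eq:E2} bounds the probability of this situation by
$$\lesssim_r\ e^{-2\omega y}\sum_{k\ge r}(y+k^4)^4\,e^k\,e^{(1+6\ep)k^4}e^{-(4/3-8\ep)k^4}\lesssim y^4e^{-2\omega y},$$
where we have used that $14\ep<1/3$. As $\omega\to1$, the proposition follows.
\end{proof}

\subsection{The lower bound}

We apply the second moment method to the polynomial weights themselves. Put $m:=n-2r$. Let $\oE$ be the set of $c=(c_j)_{r<j\le n-r}$ such that
\begin{enumerate}
\item[(i)] $\bar c_j\le0$ for all $j$, and $\bar c_{n-r}\ge-1$;
\item[(ii)] $|c_j|\le\nu_j$ for all $j$;
\item[(iii)] $\bar c_j\le-10\log\nu_j$ whenever $\nu_j\ge2r$.
\end{enumerate}
For $r<J\le n-r$, let $\oE_J$ be the projection of $\oE$ to the coordinates $j>J$, with the convention that $\Gamma(\oE_{n-r})=1$.

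\begin{lemma}\label{lemma:E}
We have $\Gamma(\oE)\gtrsim e^{-m}$ and $\Gamma(\oE_J)\lesssim e^{-(n-r-J)}(r/\nu_J)^{10}$.
\end{lemma}

\begin{proof}
Let the $c_j-\omega$ be independent with density $g$. By \eqref{eq:ballot}, condition (i) has probability $\gtrsim m^{-3/2}$. Suppose that (i) holds and that $c_j-\omega=z$. The walk with this step deleted stays below $|z|$ and ends above $-1-|z|$. By Lemma \ref{lemma:ballot}, the probability that (i) holds and (ii) fails is
$$\lesssim m^{-3/2}\sum_j\int_{|z|\ge\nu_j-1}z^4g(z)\dd z.$$
Applying the same lemma before and after the time $j$, we see that the probability that (i) holds and (iii) fails is
$$\lesssim\sum_{\nu_j\ge2r}\frac{(\log\nu_j)^8}{(j-r)^{3/2}(n-r-j)^{3/2}}\lesssim m^{-3/2}\sum_{\nu\ge2r}\frac{(\log\nu)^8}{\nu^{3/2}}.$$
Since $r$ is large, $\oE$ has probability $\gtrsim m^{-3/2}$. The first assertion follows from \eqref{eq:drift}, because $e^{-\omega^2m}\asymp e^{-m}m^{3/2}$ for $T$ large.

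Let $J<n-r$. On $\oE_J$, the partial sums $G_s=\bar c_{J+s}-\bar c_J$ satisfy $G_s\le-\bar c_J\le G_{n-r-J}+1$. So Lemma \ref{lemma:Gamma} applies with $a=1$, and with $v=10\log\nu_J-1$ if $\nu_J\ge2r$ and $v=-1$ otherwise. This gives the second assertion.
\end{proof}

Let now $\oH:=e^{r-n}\mathbb Z\cap[0,1]$ and define
$$\oW:=\int_\oE\oQ_c\dd c,\qquad Z:=\sum_{h\in\oH}\oW(\tau+h),\qquad\mathfrak m:=|\oH|\,\Gamma(\oE)\gtrsim e^r.$$

\begin{lemma}\label{lemma:second}
We have $\E Z=(1+O(1/r))\,\mathfrak m$ and $\E Z^2\le(1+O(1/r))\,\mathfrak m^2$.
\end{lemma}

\begin{proof}
The functions $\oQ_c^h$ and $\oQ_c^h\oQ_{c'}^{h'}$ are squares of real polynomials of length at most $T^{\ep/5}$. By Lemma \ref{lemma:MV}, we can replace $\E$ by $\EE$ at the cost of a factor $1+o(1)$. The first assertion then follows from \eqref{eq:EQ}.

For $h,h'\in\oH$, let $J\in[r,n-r]$ be the smallest integer such that $e^{-j}\nu_j^4\le|h-h'|$ for all $J<j\le n-r$. If $J=r$, Lemma \ref{lemma:kernel}(3) gives $\EE(\oW^h\oW^{h'})=(1+O(1/r))\Gamma(\oE)^2$. These pairs contribute at most $(1+O(1/r))\mathfrak m^2$.

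Assume that $J>r$. In the integral defining $\oW^{h'}$, we enlarge $\oE$ to $\prod_{j\le J}[-\nu_j,\nu_j]\times\oE_J$. We use Lemma \ref{lemma:kernel}(4) for $j\le J$ and Lemma \ref{lemma:kernel}(3) for $j>J$. This gives
$$\EE(\oW^h\oW^{h'})\lesssim\Gamma(\oE)\,\Gamma(\oE_J).$$
By the minimality of $J$, we have $|h-h'|<e^{-J}\nu_J^4$. So, given $h$ and $J$, there are $\lesssim e^{n-r-J}\nu_J^4$ choices for $h'$. By Lemma \ref{lemma:E}, these pairs contribute
$$\lesssim\mathfrak m\sum_J\nu_J^4(r/\nu_J)^{10}\lesssim r^5\,\mathfrak m\lesssim\mathfrak m^2/r.\qedhere$$
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:max}]
By Lemma \ref{lemma:second} and Chebyshev's inequality, $Z\ge\mathfrak m/2$ with probability $1-O(1/r)$. Let $Z'$ be the part of $Z$ coming from the points $h$ such that $\tau+h\notin\oT_r$ or $\bar Y_{n-r}(\tau+h)<-2$.

Fix $c\in\oE$. By (ii) and Lemma \ref{lemma:kernel}(2), the ratio of $\EE(\kappa_j(Y_j-c_j)^2)$ to $(\EE\kappa_j(Y_j-c_j))^2$ is at most $C\nu_j^{20}e^{2\nu_j^2}\le e^{3(n-j)^2}$. So Corollary \ref{cor:typical} applies to $\oQ_c$. Next, $\bar Y_{n-r}<-2$ implies that $|\sum_j(Y_j-c_j)|>1$. By Lemma \ref{lemma:MV}, Minkowski's inequality and Lemma \ref{lemma:kernel}(2),
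$$\lp\oQ_c\one_{\bar Y_{n-r}<-2}\rp\lesssim\Big(\sum_j\|Y_j-c_j\|_{2,\oQ_c}\Big)^2\EE\oQ_c\lesssim r^{-2}\,\EE\oQ_c.$$
Integrating over $c$ and summing over $h$, we get $\E Z'\lesssim\mathfrak m/r$.

Therefore, $Z>Z'$ with probability $1-O(1/r)$. In this case, there is $h\in[0,1]$ such that $\tau+h\in\oT_r$ and $\bar Y_{n-r}(\tau+h)\ge-2$. By Proposition \ref{prop:levels}(1),
$$\pi S(\tau+h)\ge\omega(n-2r)-2-C_r-r^4=m_T-O_r(1).$$
Together with Proposition \ref{prop:upper}, this shows that the double limit in Theorem \ref{thm:max} is $O(1/r)$. Since $r$ can be taken arbitrarily large, the theorem is proved.
\end{proof}

\section{Exponential moments}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Fix $\lambda\in\R$. The implied constants and the choices of $\ep$ and $r$ may now depend on $\lambda$. For $1\le j\le n-r$ and $k\ge r$, put
$$Q_j:=\sum_{s<(n-j)^5}\frac{(\lambda Y_j/2)^s}{s!}\qquad\text{and}\qquad\oQ^{(k)}:=\prod_{1\le j\le n-k}Q_j^2.$$
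Then, $\oQ^{(k)}$ is admissible of level $k$. By Taylor's formula, $Q_j^2=e^{\lambda Y_j}(1+O(e^{j-n}))$ when $|Y_j|\le(n-j)^4$. So Proposition \ref{prop:levels}(1) gives
\begin{equation}\label{eq:compare}
e^{-|\lambda|(1/2+3\ep)k^4}\oQ^{(k)}\lesssim e^{\lambda\pi S}\lesssim e^{|\lambda|(1/2+3\ep)k^4}\oQ^{(k)}\qquad\text{on } \oT_k.
\end{equation}
Taylor's formula and \eqref{eq:hoeffding} also give $\|Q_j-e^{\lambda Y_j/2}\|_4\lesssim e^{j-n}$. Moreover,
$$\log\EE e^{\lambda Y_j}=\sum_{p\in I_j}\Big(\frac{\lambda^2}{4p}+O(p^{-3/2})\Big).$$
By Mertens' theorem, it follows that $\EE\oQ^{(k)}\asymp e^{\lambda^2\max(n-k,0)/4}$.

Assume that $|\lambda|<8/3$ and choose $\ep$ such that $|\lambda|(\frac12+3\ep)<\frac43-8\ep$. We sum \eqref{eq:compare} over the level sets, using Lemma \ref{lemma:MV} for $k=r$ and Proposition \ref{prop:levels}(2) for $k>r$. This gives
$$\E e^{\lambda\pi S(\tau)}\lesssim_re^{\lambda^2n/4}\sum_{k\ge r}e^{|\lambda|(1/2+3\ep)k^4-(4/3-8\ep)k^4}\lesssim(\log T)^{\lambda^2/4}.$$

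Now let $\lambda$ be arbitrary and take $\ep=1/100$. Since $\EE Q_j^4\lesssim1\lesssim\EE Q_j^2$ and $r$ is large, Corollary \ref{cor:typical} applies to $\oQ^{(r)}$. Together with \eqref{eq:compare} and Lemma \ref{lemma:MV}, it yields
$$\E e^{\lambda\pi S(\tau)}\gtrsim_r\E\big((\oQ^{(r)}\one_{\oT_r})(\tau)\big)\ge\tfrac12\,\EE\oQ^{(r)}\gtrsim_r(\log T)^{\lambda^2/4}.$$
As $r$ only depends on $\lambda$, this proves the theorem.
\end{proof}

\end{document}
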